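\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Facets of random polytopes obtained by matrices with $\pm1$ entries.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\conv}{\mathop{\rm conv}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an $N\times n$ matrix of independent random signs and let $K_N$ be the convex hull, or the absolute convex hull, of its rows. We show that for $N=e^{\alpha n+o(n)}$, $0<\alpha<\ln 2$, the number of facets of $K_N$ is, with high probability,
$$
 \big(\Psi(\alpha)+o(1)\big)^n\sqrt{n!},
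$$
where $\Psi$ is an explicit function. Its maximum equals $\pi$ and corresponds to $N=(e/2)^n$. This sharpens the lower bounds of \cite{BP,GGM2,Fr} and provides a matching upper bound. We also show that almost all $0/1$ polytopes in $\RR^n$ have only $(\ln n)^{O(n)}$ facets.
\end{abstract}

\noindent
{\small {\bf AMS 2020 Classification:} primary: 52A22, 52B05, 60D05; secondary: 52A23, 52B12, 60B20.}

\section{Introduction}

Let $\Gamma$ be an $N\times n$ matrix, $N\le 2^n$, whose entries are independent and equal $\pm1$ with probability $1/2$. We denote by $K_N$ either the absolute convex hull $\Gamma^*B_1^N$ of its rows or their convex hull; the results hold for both. Up to an affine map, the latter is the random $0/1$ polytope. Our subject is the number $f(K_N)$ of facets, that is, of faces of dimension $n-1$.

The metric structure of $K_N$ is well understood. Dyer, F\"uredi and McDiarmid \cite{DFM} showed that it starts to fill the cube at $N=(2/\sqrt e+o(1))^n$. The inclusion
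\begin{equation}\label{incl}
 \Gamma^*B_1^N\supset c\,\big(B_\infty^n\cap\sqrt{\ln(N/n)}\,B_2^n\big),
\end{equation}
which gives the order of the volume radius, was proved in \cite{GH,LPRT}. Gu\'edon, Litvak and Tatarko \cite{GLT} extended it to heavy tailed entries (see also \cite{GKKMR}).

Much less is known about the facets (see the survey \cite{Z} for background). B\'ar\'any and P\'or \cite{BP} used $K_N$ to show that a $0/1$ polytope can have $(cn/\ln n)^{n/4}$ facets. Gatzouras, Giannopoulos and Markoulakis \cite{GGM1,GGM2} improved this to $(cn/\ln n)^{n/2}$, and recently Friedland \cite{Fr} removed the logarithm. Related estimates for product and log-concave measures were obtained by Brazitikos and Pafis \cite{BrP}. In the other direction, every $0/1$ polytope has at most $C(n-2)!$ facets \cite{FKR}, and Castillo and Ferroni \cite{CF} constructed examples with almost factorially many. We are not aware of a better upper bound for $f(K_N)$ when $N$ is exponential in $n$, so that the known bounds leave a gap between $n^{n/2}$ and $n^n$.

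We determine $f(K_N)$ up to a factor $e^{o(n)}$. For $|x|\le1$ and $0\le\alpha\le\ln2$ set
$$
 I(x)=\frac{1+x}2\ln(1+x)+\frac{1-x}2\ln(1-x),\qquad
 \Psi(\alpha)=\inf_{t\in\RR}\int_{-1}^1\frac{e^{t(\alpha-I(x))}}{\sqrt{1-x^2}}\,dx .
$$
The function $\Psi$ is positive on $(0,\ln2)$ and vanishes at both endpoints.

\begin{theorem}\label{main}
Let $n\to\infty$ and $N=N(n)\le 2^n$.

\noindent a) If $(\ln N)/n\to\alpha$, then $\big(f(K_N)/\sqrt{n!}\big)^{1/n}\to\Psi(\alpha)$ in probability.

\noindent b) If $(\ln n)^{120}\le\ln N=o(n)$, then $f(K_N)^{1/n}/\sqrt{\ln N}\to\sqrt{4\pi}$ in probability.

\noindent Both limits remain valid with $\E f(K_N)$ in place of $f(K_N)$.
\end{theorem}

Taking $t=0$ shows that $\Psi\le\pi$. Equality holds only when $\alpha$ is the mean of $I$ under the arcsine law, which is $1-\ln 2$. Hence
$$
 \max_{N\le 2^n}\E f(K_N)=(\pi+o(1))^n\sqrt{n!},
$$
and the maximum is attained at $N=(e/2+o(1))^n$, well after the volume threshold. In particular, no choice of $N$ takes the random construction beyond the exponent $n/2$. The asymptotics in b) is the same as for Gaussian polytopes \cite{BLR}. We do not obtain sharp asymptotics when $\ln N<(\ln n)^{120}$ or $N=2^{n-o(n)}$. However, for a polytope chosen uniformly among all $0/1$ polytopes we have a much smaller upper bound.

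\begin{theorem}\label{typical}
For large $n$, all but a fraction $\exp(-cn\ln^2n)$ of the sets $V\subset\{0,1\}^n$ satisfy $f(\conv V)\le(\ln n)^{20n}$, where $c>0$ is an absolute constant.
\end{theorem}

As in \cite{DFM,BP}, we study the cap cut off by a facet using an exponential change of measure. As in the Littlewood--Offord approach to random matrices \cite{RV}, we separate normals with arithmetic structure from generic ones. For generic normals a local limit theorem holds, and we count the facets by an inequality of Kac--Rice type. The Jacobian in this inequality is regularized, so no lower bound on determinants of sign matrices is needed. It produces the factor $\sqrt{n!}$, while $\Psi(\alpha)^n$ is the volume, in the Fisher information metric, of the set of relevant changes of measure.

The main difficulty comes from structured normals, whose coordinates may live on many different scales. The key ingredient here is Theorem~\ref{cover}, which replaces such a normal by vectors with few distinct coordinates while controlling the measure of the cap. Rounding of weights was used to count knapsack solutions by Dyer \cite{Dy}. Nets with coordinate-dependent mesh appear in \cite{RT,GLT}, and nets obtained by random rounding in \cite{Liv}. Our rounding may enlarge the cap considerably, but by McMullen's upper bound theorem we pay only the square root of this loss. Theorem~\ref{typical} is a second application of Theorem~\ref{cover} and is proved in the last section.

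\section{Notations}\label{not}

Throughout, $n$ is large and $\ell=\ln n$. The letters $C,c$ denote positive absolute constants which may change from line to line. All $o(\cdot)$ terms are uniform over the vectors, sets and hyperplanes under consideration. We write $|\cdot|$ for both cardinality and volume. Let $Q=\{-1,1\}^n$ and let $\mu$ be the uniform probability on $Q$. A {\it halfspace} is a set $\{x\in Q: h(x)>0\}$ with $h$ affine; non-strict inequalities give the same sets.

For $y\in[-1,1]^n$ put $I(y)=\sum_iI(y_i)$. For $\theta\in\RR^n$ put
$$
 \Lambda(\theta)=\sum_i\ln\cosh\theta_i,\qquad Y(x)=\la\theta,x\ra,\qquad
 \mu_\theta(x)=e^{Y(x)-\Lambda(\theta)}\mu(x).
$$
Under $\mu_\theta$ the coordinates are independent, with means $m_i=\tanh\theta_i$ and variances $v_i=\cosh^{-2}\theta_i$. The less likely sign of $x_i$ has probability $(1+e^{2|\theta_i|})^{-1}\in[v_i/4,v_i/2]$. We write $\E_\theta$ for the expectation and $\tau^2=\tau(\theta)^2=\sum v_i\theta_i^2$ for the variance of $Y$. Since $I(m)=\la\theta,m\ra-\Lambda(\theta)$, $\nabla I(m)=\theta$ and $I''\ge1$, we have
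\begin{equation}\label{convex}
 I(y)\ge\la\theta,y\ra-\Lambda(\theta)+\tfrac12\|y-m\|_2^2,\qquad
 \tau^2\le\sum_i\min(1,\theta_i^2)\le CI(m).
\end{equation}
We also set
$$
 r(\theta)=\sum_iv_i\min(1,\theta_i^2),\qquad
 \Delta(\theta)=\min_{1/(6\ell)\le t\le\ell^5}\ \sum_iv_i\sin^2(t\theta_i).
$$

The {\it cap} of a hyperplane $H=\{\la a,x\ra=b_0\}$, $b_0>0$, is $H^+=\{x\in Q:\la a,x\ra>b_0\}$. We call $H$ {\it proper} if $0<\mu(H^+)<1/2$. In this case $\mu_{\lambda a}(H^+)\to1$ as $\lambda\to\infty$, so we can and do normalize $(a,b_0)$ by $\mu_a(H^+)=1/2$. The {\it parameters} of $H$ are
$$
 \theta_i={\rm sign}(a_i)\min(|a_i|,5\ell),\qquad b=b_0-\|a\|_1+\|\theta\|_1,\qquad w=e^{\Lambda(\theta)-b}.
$$
By the definition of $\mu_\theta$, for every $A\subset Q$ and $s\in\RR$,
\begin{equation}\label{change}
 \mu\big(A\cap\{Y\ge b-s\}\big)\le e^sw\,\mu_\theta(A).
\end{equation}
A proper hyperplane is {\it generic} if $\Delta(\theta)\ge\ell^5$, and {\it structured} otherwise.

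\section{Construction of deterministic coverings.}

The following theorem places any $n$ vertices of the cube lying on a structured hyperplane in a small set taken from a short list.

\begin{theorem}\label{cover}
Let $\ell^2\le R\le n^{1/3}$. There are families $\cB_1,\cB_2$ of subsets of $Q$ with
$$
 |\cB_1|\le\ell^{14n},\qquad|\cB_2|\le(\ell^{16}R)^n,
$$
such that the following holds for every structured $H$ and every $S\subset H\cap Q$ with $|S|=n$.

\noindent a) If $r(\theta)\ge R$, then $S$ lies in some $B\in\cB_1$ with $\mu(B)\le C\,(I(m)/R)\,\mu(H^+)$.

\noindent b) Let $r(\theta)<R$. Assume that $S\subset A^*=\{x\in Q:\la a^*,x\ra>b^*\}$, where $a^*$ has no zero coordinates and $\|a^*-a\|_\infty\le1/n$. Then $S$ lies in some $B\in\cB_2$ with $\mu(B)\le C(\mu(H^+)+\mu(A^*))$.
\end{theorem}

\subsection{Basic facts about caps.}

\begin{lemma}\label{tilt}
Let $H$ be proper and let $E=\{x\in Q:\theta_ix_i=-5\ell\mbox{ for some }i\}$.

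\noindent a) $Y(x)-b\ge\la a,x\ra-b_0$ on $Q$, with equality outside $E$, and $\mu_\theta(E)\le n^{-9}$.

\noindent b) $\mu_\theta(Y>b)=1/2+o(1)$, $|b|\le5n\ell$, and $|\ln(1/w)-I(m)|\le C\sqrt{I(m)}$.

\noindent c) $\mu(H^+)\le w\le n^4\mu(H^+)$.

\noindent d) There is a family $\cB_0$ of at most $n^{2n}$ sets, independent of $H$, such that $H^+\cup(H\cap Q)$ lies in some $B\in\cB_0$ with $\mu(B)\le n^5\mu(H^+)$.
\end{lemma}

\begin{proof}
The two sides in a) differ by $\sum_i(|a_i|-|\theta_i|)(1-x_i\,{\rm sign}\,a_i)$, and a coordinate with $|\theta_i|=5\ell$ takes its less likely sign with probability at most $n^{-10}$. This proves a). It also shows that $\mu_a$ and $\mu_\theta$ are at total variation distance at most $n^{-9}$, which gives the first two claims of b). By Chebyshev's inequality $|b-\la\theta,m\ra|\le2\tau$, and the third claim follows from (\ref{convex}).

The first inequality in c) follows from (\ref{change}). For the second, take independent $x,x'$ with law $\mu_a$. With probability at least $1/4-2/n$ we have $x\in H^+$, $x'\notin H^+$, and $x_i=x_i'$ whenever $|a_i|>\ell$. Turn $x$ into $x'$ one coordinate at a time. Each intermediate vector has law $\mu_a$, and on the above event one of the first $n$ of them satisfies $b_0<\la a,\cdot\ra\le b_0+2\ell$. This slab therefore has $\mu_a$-measure at least $1/(5n)$, whence $\mu(H^+)\ge e^{\Lambda(a)-b_0}/(5n^3)$. Since $\ln\cosh s-|s|=\ln\big((1+e^{-2|s|})/2\big)$, we have $|\Lambda(a)-b_0-\ln w|\le n^{-9}$, and c) follows.

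For d), round $\theta$ to a nearest $\theta^\circ\in n^{-1}\mathbb Z^n$ and take $B=\{\la\theta^\circ,x\ra\ge\lfloor b\rfloor-1\}$. There are at most $(11n\ell)^{n+1}$ such sets, and $\{Y\ge b\}\subset B\subset\{Y\ge b-3\}$. Now apply (\ref{change}) and c).
\end{proof}

By the Sauer--Shelah lemma, affine inequalities cut out at most $(M+1)^{d+1}$ subsets from a set of $M$ points in $\RR^d$. Let $\cH_J$ be the family of halfspaces that can be defined by a vector whose coordinates have at most $J$ distinct absolute values. Once the signs and the partition of the coordinates are fixed, such a set is given by an affine inequality in the $J$ signed partial sums. The vector of these sums takes at most $(n+1)^J$ values. Hence
\begin{equation}\label{few}
 |\cH_J|\le(2J)^n\big((n+1)^J+1\big)^{J+1}\le(3J)^n\qquad\mbox{for }1\le J\le n^{2/5}.
\end{equation}
These families are invariant under changes of signs of the coordinates.

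\subsection{Auxiliary statements}

\begin{lemma}\label{round}
Let $H$ be structured and $S\subset H\cap Q$, $|S|=n$. Then $S$ lies in some $B_1\in\cH_{\ell^{13}}$ with $\mu(B_1\setminus\{Y\ge b-1/2\})\le\mu(H^+)$.
\end{lemma}

\begin{proof}
We may assume that all $\theta_i\ge0$. Let $t$ attain the minimum in $\Delta(\theta)$ and let $d_i\le\theta_i$ be the distance from $\theta_i$ to $(\pi/t)\mathbb Z$. Since $|\sin(t\theta_i)|\ge2td_i/\pi$, we have $\sum v_id_i^2\le C\ell^7$. Consider the grid formed by the points
$$
 z,\quad z\pm n^{-2}(1+\ell^{-5})^j,\qquad z\in(\pi/t)\mathbb Z\cap[0,10\ell],\quad 0\le j\le3\ell^6 .
$$
It has at most $\ell^{13}$ points, and $\theta_i$ lies between two of them which are at distance $\delta_i\le\ell^{-5}d_i+n^{-2}$. With $M=20\ell$ we get $M\delta_i\le1$ and $M^2\sum v_i\delta_i^2\le1$.

Independently for each $i$, let $\theta_i'$ be one of these two points, with probabilities chosen so that $\E e^{2M(\theta_i'-\theta_i)}=1$. Then
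$$
 \E e^{-2M(\theta_i'-\theta_i)}\le2\cosh(2M\delta_i)-1\le1+CM^2\delta_i^2 .
$$
The affine function $Y'(x)=Y(x)-2\sum_{i:\,x_i=-1}(\theta_i'-\theta_i)$ has linear part $\theta'$. Put $B_1=\{Y'\ge b-1/8\}$. If $x\in S$, then $Y(x)\ge b$ and $\E e^{M(Y(x)-Y'(x))}=1$, so $\pp(x\notin B_1)\le n^{-2}$. If $Y(x)<b-1/2$, then
$$
 \pp(x\in B_1)\le\E e^{M(Y'(x)-b+1/8)}\le n^{-7}e^{Y(x)-b}\prod_{i:\,x_i=-1}(1+CM^2\delta_i^2).
$$
Integrating with respect to $\mu$ we obtain
$$
 \E\,\mu(B_1\setminus\{Y\ge b-1/2\})\le n^{-7}w\exp\Big(CM^2\sum_iv_i\delta_i^2\Big)\le Cn^{-3}\mu(H^+).
$$
Thus both requirements hold with positive probability.
\end{proof}

The next lemma compares the measures of parallel halfspaces. Fix $\theta\in\RR^n$, $\delta>0$, an affine function $h$ with linear part $u$, and disjoint sets of coordinates $T_1,\dots,T_k$, called blocks. A block is {\it useful} at $x\in Q$ if reversing the signs of $x$ on this block increases $h$ by at least $\delta$.

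\begin{lemma}\label{flip}
a) Let $s>0$ be the $\mu_\theta$-mean of the number of useful blocks. There is $G\subset Q$ with $\mu_\theta(G^c)\le e^{-s/8}$ such that every $A\subset Q$ invariant under the $k$ reversals satisfies
$$
 \mu(A\cap G\cap\{h>-\delta\})\le(2k/s)\,\mu(A\cap\{h>0\}).
$$
b) If $\sum_{i\in T_j}u_i^2\ge\delta^2$ and $\sum_{i\in T_j}\theta_i^2\le3$, then $T_j$ is useful with $\mu_\theta$-probability at least $c$.
\end{lemma}

\begin{proof}
a) Let $G$ consist of the points with at least $s/2$ useful blocks. The blocks are independent, so Chernoff's inequality bounds $\mu_\theta(G^c)$. Each point of the set on the left is sent to the set on the right by at least $s/2$ reversals, and each point has at most $k$ preimages.

b) The event $F$ in question is $\{\sum_{T_j}u_ix_i\le-\delta/2\}$. By the Paley--Zygmund inequality and symmetry, $\mu(F)\ge3/32$. By the Cauchy--Schwarz inequality, $\mu(F)^2\le\mu_\theta(F)\prod_{T_j}\cosh^2\theta_i\le e^3\mu_\theta(F)$.
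\end{proof}

\subsection{Proof of Theorem \ref{cover}}

Let $\cB_1=\cH_{\ell^{13}}$, and let $\cB_2$ consist of the sets $B_1\cap(B_2\cup B_3)$ with $B_1\in\cB_1$, $B_2\in\cH_{R\ell^2}$, $B_3\in\cH_2$. The bounds on the cardinalities follow from (\ref{few}). Given $H$ and $S$, take $B_1$ from Lemma~\ref{round} and put
$$
 L=\{i:|\theta_i|\ge1\},\qquad U=\{i:|\theta_i|<1\}.
$$

a) We apply Lemma~\ref{flip} with $h=Y-b$, $\delta=1$ and $A=Q$. Each $i\in L$ forms a block, which is useful with probability at least $v_i/4$. We split $U$ into blocks with $1\le\sum\theta_i^2<2$ and a remainder with $\sum\theta_i^2<1$. Then $k\le CI(m)$ by (\ref{convex}), and $s\ge c\,r(\theta)\ge cR$. By (\ref{change}) and Lemma~\ref{tilt}, $\mu(Y>b)\le2\mu(H^+)$ and
$$
 \mu(Y\ge b-1/2)\le\frac{CI(m)}R\,\mu(Y>b)+2we^{-cR}.
$$
Since $R\ge\ell^2$ and $I(m)\ge cR$, the set $B_1$ is as required.

\smallskip

b) We may assume that all $a_i^*>0$, so that $\theta_i\ge1$ on $L$. Write
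\begin{equation}\label{knap}
 h(x)=\la a^*,x\ra-b^*=h(1,\dots,1)-2\sum_{i:\,x_i=-1}a_i^* .
\end{equation}
We round the coefficients first on $L$ and then on $U$.

\smallskip\noindent{\bf Step 1.} Let $q=\lceil2R\rceil$ and let $A$ be the set of points with at most $q$ negative coordinates in $L$. Then $A^c\in\cH_2$. The $\mu_\theta$-mean of the number of such coordinates is at most $R/2$, so $\mu_\theta(A^c)\le e^{-R}$.

Relabel $L$ as $\{1,\dots,|L|\}$ so that $a_i^*$ is non-decreasing. Put $i_1=1$ and $i_{j+1}=i_j+\lceil i_j/(2q)\rceil$. In the last sum of (\ref{knap}) replace $a_i^*$ by $a^*_{i_j}$ for $i\in L$, $i_j\le i<i_{j+1}$. We get an affine function $h_1\ge h$ with at most $CR\ell$ distinct coefficients on $L$. We claim that
\begin{equation}\label{shift}
 \mu(A\cap\{h_1>0\})\le2\mu(A^*).
\end{equation}
By averaging, there is a residue class modulo $2q$ in $L$ on which at least half of the points of $A\cap\{h_1>0\}$ have no negative coordinate. Delete this class and let $\iota(i)$ be the rank of $i$ among the remaining elements of $L$. For $i_j\le i<i_{j+1}$,
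$$
 \iota(i)\le i-\lfloor(i_j-1)/(2q)\rfloor\le i_j .
$$
For each of the points just mentioned, replace its set of negative coordinates in $L$ by the image of this set under $\iota$. This map $x\mapsto x'$ is injective and $h(x')\ge h_1(x)>0$, which proves (\ref{shift}).

\smallskip\noindent{\bf Step 2.} We find $B_2\in\cH_{R\ell^2}$ and $Z\subset Q$ such that
\begin{equation}\label{step2}
 S\subset B_2,\qquad\mu_\theta(Z)\le n^{-5},\qquad\mu\big((A\cap B_2)\setminus Z\big)\le C\mu(A^*).
\end{equation}
If $|U|\le3R$, take $B_2=\{h_1>0\}$ and $Z=\emptyset$. Assume that $|U|>3R$. On $U$ we have $a_i=\theta_i$ and $\sum_U\theta_i^2\le R\cosh^2(1)$, so $\sum_U(a_i^*)^2\le3R$. Hence there is $\delta\in(0,1]$ with
$$
 \sum_{i\in U}\min\big(1,(a_i^*/\delta)^2\big)=3R .
$$
Each $i\in U$ with $a_i^*\ge\delta$ forms a block; there are at most $3R$ of them. We split the rest of $U$ into blocks with $\delta^2\le\sum(a_i^*)^2<2\delta^2$ and a remainder with $\sum(a_i^*)^2<\delta^2$. In total there are at least $R$ blocks, and all of them satisfy the assumptions of Lemma~\ref{flip} b) for $h_1$. That lemma and (\ref{shift}) give a set $G$ with
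$$
 \mu_\theta(G^c)\le e^{-cR},\qquad\mu(A\cap G\cap\{h_1>-\delta\})\le C\mu(A^*).
$$
Now round the coefficients $a_i^*<\delta$, $i\in U$, of $h_1$, independently and without bias, to adjacent points of the grid $\{0\}\cup\{\delta(1+1/R)^{-j}:0\le j\le2R\ell\}$. The resulting function $h_2$ has at most $CR\ell$ distinct coefficients. The rounding intervals have lengths at most $a_i^*/R+\delta/n$, and the squares of these lengths sum to at most $C\delta^2/R$. By Hoeffding's inequality, $\pp(|h_2(x)-h_1(x)|\ge\delta/2)\le2e^{-cR}$ for every $x\in Q$. Since $R\ge\ell^2$, for some realization the sets
$$
 B_2=\{h_2>-\delta/2\},\qquad Z=G^c\cup\{|h_2-h_1|\ge\delta/2\}
$$
satisfy (\ref{step2}).

\smallskip

Finally, $B=B_1\cap(B_2\cup A^c)$ contains $S$. By Lemma~\ref{round}, (\ref{change}) and (\ref{step2}),
$$
 \mu(B)\le\mu(H^+)+2w\,\mu_\theta(Z\cup A^c)+C\mu(A^*)\le2\mu(H^+)+C\mu(A^*).
$$
This completes the proof. \qed

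\section{Facets of Random Polytopes}

In this section $n^{3/2}\le N\le2^n$, and
$$
 p=\ln N,\qquad R=(p+\ell^6)^{1/3}\in[\ell^2,n^{1/3}].
$$
Let $V\subset Q$ be the vertex set of $K_N$. A facet is {\it trivial} if it lies in a facet of the cube; there are at most $2n$ of those. A proper hyperplane $H$ is {\it admissible} if $n^{-15}\le N\mu(H^+)\le n\ell^2$. By Lemma~\ref{tilt}, its parameters then satisfy
\begin{equation}\label{adm}
 \ln(1/w)\ge p-6\ell,\qquad I(m)\le CR^3,\qquad|I(m)-p|\le CR^{3/2}.
\end{equation}

\subsection{Structured facets}

\begin{theorem}\label{struct}
With probability at least $1-n^{-2n}$ the following holds. The origin is an interior point of $K_N$. Every non-trivial facet spans an admissible hyperplane and has at most $n^7$ vertices. At most $(\ell^{18}R)^n$ of these hyperplanes are structured.
\end{theorem}

\begin{remark}{\rm
On this event every point $y$ of a non-trivial facet satisfies $\la\theta,y\ra\ge b$ by Lemma~\ref{tilt} a). So (\ref{convex}) and (\ref{adm}) give
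\begin{equation}\label{bdry}
 I(y)\ge p-6\ell+\tfrac12\|y-m\|_2^2 .
\end{equation}
In particular $K_N\supset\{y\in(-1,1)^n:I(y)<\ln(N/n^6)\}$, which is a form of (\ref{incl}) in the spirit of \cite{DFM}.}
\end{remark}

We need two lemmas. The first one uses the double sampling argument of Vapnik and Chervonenkis \cite{VC}.

\begin{lemma}\label{net}
Let $X$ contain each point of $Q$ independently, with the same probability lying in $[N2^{-n-1},N2^{-n}]$. With probability at least $1-e^{-cn\ell^2}$, every halfspace $A$ with $N\mu(A)\ge n\ell^2$ contains more than $n$ points of $X$.
\end{lemma}

\begin{proof}
By perturbing and translating the hyperplane, we can shrink a violating halfspace to one with exactly $\lceil n\ell^22^n/N\rceil$ points. Its measure is less than $1/4$, while $\mu(\la a,x\ra>0)\ge1/4$ for all $a\ne0$. Hence it is the cap of a proper hyperplane and lies in some $B\in\cB_0$ with $N\mu(B)\le n^7$.

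Fix such a $B$ and let $X'$ be an independent copy of $X$. If $X$ admits a violating $A\subset B$, then $|A\cap X'|\ge n\ell^2/4$ with conditional probability at least $1/2$. The set $T=(X\cup X')\cap B$ has at most $n^8$ points with probability at least $1-e^{-n^2}$, and then halfspaces cut out at most $n^{Cn}$ of its subsets. Given $T$, its points belong to $X$ independently with probability at least $1/2$. So a fixed subset of size at least $n\ell^2/4$ contains at most $n$ points of $X$ with probability at most $e^{-cn\ell^2}$. It remains to sum over the subsets and over $B$.
\end{proof}

\begin{lemma}\label{cut}
For every $d$-dimensional polytope there is an affine function which is positive at $d+1$ affinely independent vertices and negative at all other vertices.
\end{lemma}

\begin{proof}
The case $d=0$ is clear. By induction take such a function $g$ for one facet. Let $h$ be an affine function vanishing on this facet and positive at the remaining vertices. After a small perturbation of $g$, the ratios $g/h$ at the remaining vertices are distinct. Take $g-sh$ with $s$ slightly smaller than the largest ratio.
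\end{proof}

We also use the upper bound theorem \cite{McM}. It implies that the convex hull of at most $M$ points in $\RR^n$, $M\ge n$, has at most $(CM/n)^{n/2}$ faces of dimension $n-1$.

\medskip\noindent{\bf Proof of Theorem \ref{struct}.}
Let $\cB=\cB_0\cup\cB_1\cup\cB_2$, so that $|\cB|\le2n^{2n}$. With probability at least $1-n^{-2n}$ we have:

\smallskip
(i) every halfspace $A$ with $|V\cap A|\le n$ satisfies $N\mu(A)<n\ell^2$;

(ii) $|V\cap B|\le4N\mu(B)+2n\ell^2$ for every $B\in\cB$;

(iii) $|V\cap B|<n$ for every $B\in\cB$ with $N\mu(B)\le n^{-10}$.
\smallskip

\noindent Indeed, if the number of rows is Poisson with mean $N$, then Lemma~\ref{net} applies to the set of rows. Conditioning this number to equal $N$ costs a factor at most $C2^{n/2}$, which gives (i). For a fixed $B$, property (ii) fails with probability at most $2e^{-n\ell^2}$, by Chernoff's inequality for the numbers of rows in $B$ and in $-B$. If (iii) fails for $B$, then at least $n/2$ rows lie in $B\cup(-B)$, which has probability at most $(2n^{-10})^{n/2}$.

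Assume (i)--(iii). By (i), $V$ meets every halfspace $\{\la a,x\ra>0\}$, $a\neq0$, so the origin is interior. Let $H$ be spanned by a non-trivial facet $F$. Then $H$ does not support the cube, so $H^+\ne\emptyset$. As $V\cap H^+=\emptyset$, we have $N\mu(H^+)<n\ell^2$. Applying (ii) and (iii) to the set from Lemma~\ref{tilt} d), we see that $F$ has at most $n^7$ vertices and that $H$ is admissible.

Let $g$ be the function given by Lemma~\ref{cut} for $F$, and let $S$ be the set of $n$ vertices of $F$ where it is positive. Add a small positive multiple of $g$ to $\la a,x\ra-b_0$, and perturb the result to make all coefficients non-zero. We obtain a halfspace $A^*$ as in Theorem~\ref{cover} b) with $V\cap A^*=S$. By (i), $N\mu(A^*)<n\ell^2$.

Let $H$ be structured. By Theorem~\ref{cover}, (\ref{adm}) and (ii), $S$ lies either in some $B\in\cB_1$ with $|V\cap B|\le CR^2n\ell^2$, or in some $B\in\cB_2$ with $|V\cap B|\le Cn\ell^2$. In both cases $H$ is spanned by an $(n-1)$-dimensional face of $\conv(V\cap B)$. By the upper bound theorem, the number of such $H$ is at most
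$$
 |\cB_1|(CR\ell)^n+|\cB_2|(C\ell)^n\le(\ell^{18}R)^n .
$$
This completes the proof. \qed

\subsection{Generic facets}

Put $\sigma(s)=1/\cosh s+\ell^{-2}$ and $d\sigma(\theta)=\prod_i\sigma(\theta_i)\,d\theta$, and let
$$
 \Theta=\big\{\theta\in[-6\ell,6\ell]^n:|I(m)-p|\le R^2\big\},\qquad\Sigma=\int_\Theta d\sigma .
$$
For an $n\times n$ matrix $W$ with singular values $s_j(W)$ define
$$
 D(W)=\det(W^*W+n\ell^{-2}\,{\rm Id})^{1/2}=\prod_j\big(s_j(W)^2+n\ell^{-2}\big)^{1/2}.
$$
For an $n$-tuple $S$ of points of $Q$, let $W(S,\theta)$ be the matrix with rows $\big((x_i-m_i)/\sigma(\theta_i)\big)_{i\le n}$, $x\in S$, and let $D(S,\theta)=D(W(S,\theta))$.

A {\it basis} is a set $S$ of $n$ affinely independent points of $Q$ whose affine hull $H_S$ is admissible and generic. We denote by $\theta_S$ the parameter of $H_S$. A basis {\it appears} if $S\subset V$ and $V\cap H_S^+=\emptyset$.

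\begin{theorem}\label{gen}
The expected number of bases that appear is at most $e^{o(n)}\sqrt{n!}\,\Sigma$. For every fixed $\xi\in(0,1)$, the expected number of those which appear and satisfy
\begin{equation}\label{bad}
 D(S,\theta_S)>e^{\xi n}\sqrt{n!}\qquad\mbox{or}\qquad|V\cap H_S|\ge(1+\xi)n
\end{equation}
is at most $o(1)^n\sqrt{n!}\,\Sigma$.
\end{theorem}

\subsubsection{Basic facts about local limits and determinants.}

Let $\eps=\ell^{-4}$, let $g$ be a standard Gaussian variable with density $\varphi$, and let $\varphi_\eps$ be the density of $\eps g$.

\begin{lemma}\label{llt}
a) If $\|\theta\|_\infty\le6\ell$ and $\Delta(\theta)\ge\ell^4$, then $\ell^3\le\tau\le\sqrt n$ and, uniformly in $y\in\RR$,
$$
 \tau\,\E_\theta\varphi_\eps(Y-y)=\varphi\big((y-\E_\theta Y)/\tau\big)+o(1).
$$
b) If $H$ is generic, then $\mu(H^+)=(1+o(1))\,w/(\sqrt{2\pi}\,\tau)$ and $\mu(H\cap Q)=o(\mu(H^+))$.
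\end{lemma}

\begin{proof}
a) Taking $t=1/(6\ell)$ in the definition of $\Delta$ gives $\tau\ge\ell^3$, and $\tau\le\sqrt n$ by (\ref{convex}). Thus $\|\theta\|_\infty=o(\tau)$ and $Y$ obeys the central limit theorem. The function $\E_\theta\varphi_\eps(Y-y)$ is the density of $Y+\eps g$, with $g$ independent of $Y$. The modulus of the corresponding characteristic function is at most
$$
 \exp\Big(-\frac12\sum_iv_i\sin^2(t\theta_i)-\frac{\eps^2t^2}2\Big).
$$
This is at most $e^{-c\tau^2t^2}$ for $|t|\le1/(6\ell)$ and at most $e^{-\ell^4/2}$ for $1/(6\ell)\le|t|\le\ell^5$. Its integral over $|t|\ge\ell^5$ is at most $e^{-c\ell^2}$. The claim follows by Fourier inversion and dominated convergence.

b) By a), $Y$ falls in a given interval of length $s$ with $\mu_\theta$-probability at most $C(s+\eps)/\tau$. By Lemma~\ref{tilt} b) and the central limit theorem, $b=\E_\theta Y+o(\tau)$. The function $F(s)=e^{-s}{\bf 1}_{s>0}$ has bounded variation, so
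$$
 \frac{\mu(Y>b)}w=\E_\theta F(Y-b)=\E F(Y+\eps g-b)+O(\eps/\tau)=\frac{1+o(1)}{\sqrt{2\pi}\,\tau}.
$$
Also $\mu(Y=b)\le C\eps w/\tau$. By Lemma~\ref{tilt} a) and (\ref{change}), these two measures differ from $\mu(H^+)$ and $\mu(H\cap Q)$ by at most $wn^{-9}$.
\end{proof}

If $W'$ has entries bounded by $C\ell^2$ and $W'-W$ has rank at most one, then $s_1(W')\le Cn\ell^2$ and $s_{j+1}(W')\le s_j(W)$. Therefore
\begin{equation}\label{rank}
 |\det W'|\le D(W')\le\min\big(nD(W),\,n^{2n}\big).
\end{equation}
The concentration step in the next lemma follows Guionnet and Zeitouni \cite{GZ}.

\begin{lemma}\label{det}
If $S$ consists of $n$ independent points with law $\mu_\theta$, then
$$
 \pp\big(D(S,\theta)>e^{2n/\ell}\sqrt{n!}\big)\le C\exp(-cn^2/\ell^8).
$$
\end{lemma}

\begin{proof}
The entries of $W=W(S,\theta)$ are independent, centered, and have variance at most one. So each minor of order $k$ has second moment at most $k!$. By the Cauchy--Binet formula,
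$$
 \E D^2\le\sum_{j=0}^n(n\ell^{-2})^j\binom nj^2(n-j)!\le n!\sum_j\frac{(n/\ell)^{2j}}{(j!)^2}\le n!\,e^{2n/\ell}.
$$
Hence $\E\ln D\le\ln\sqrt{n!}+n/\ell$.

The even function $\chi(s)=\frac12\ln(s^2+n\ell^{-2})$ satisfies $\int|\chi''|\le C\ell/\sqrt n$. It is therefore a difference of two even convex $(C\ell/\sqrt n)$-Lipschitz functions. Consequently $\ln D=\sum_j\chi(s_j(W))$ is a difference of two convex functions of $W$, each $C\ell$-Lipschitz in the Hilbert--Schmidt norm. As functions of the $n^2$ signs they are $C\ell^3$-Lipschitz. By Talagrand's inequality \cite{Tal}, a convex $\lambda$-Lipschitz function of independent $[-1,1]$-valued variables deviates from its mean by more than $t$ with probability at most $Ce^{-ct^2/\lambda^2}$. Apply this to both functions with $t=n/(2\ell)$.
\end{proof}

\subsubsection{The individual estimate.}

Let $\Theta'=\{\theta\in\Theta:\Delta(\theta)\ge\ell^4\}$. For $\theta'\in\Theta'$ and $b'\in\RR$ define a measure on $Q$ by
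$$
 \nu_{\theta',b'}(x)=\sqrt{2\pi}\,\tau(\theta')\,\mu_{\theta'}(x)\Big(\varphi_\eps(\la\theta',x\ra-b')+\eps^{-1}{\bf 1}\{\min_i\theta_i'x_i\le-4\ell\}\Big).
$$
The event in the indicator has $\mu_{\theta'}$-probability at most $n^{-7}$. By Lemma~\ref{llt} a),
\begin{equation}\label{mass}
 \nu_{\theta',b'}(Q)\le1+o(1),\qquad\nu_{\theta',b'}\le n\mu_{\theta'} .
\end{equation}

\begin{lemma}\label{ind}
For every basis $S$ there is $\Theta_S\subset\Theta'$, on which $D(S,\theta')\ge e^{-o(n)}D(S,\theta_S)$, such that
$$
 |H_S^+|^{-n}\le e^{o(n)}\int_{\Theta_S}\int_{-6n\ell}^{6n\ell}D(S,\theta')\prod_{x\in S}\nu_{\theta',b'}(x)\,db'\,d\sigma(\theta').
$$
\end{lemma}

\begin{proof}
Let $\theta,b,w$ be the parameters of $H_S$ and let $W=W(S,\theta)$. Consider the ellipsoid
$$
 \mathcal U=\big\{u\in\RR^n:\|Wu\|_2^2+n\ell^{-2}\|u\|_2^2\le4n\eps^2\big\}.
$$
For $u\in\mathcal U$ and $|s|\le1/n$ put
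$$
 \theta_i'=\theta_i+u_i/\sigma(\theta_i),\qquad b'=b+\la\theta'-\theta,m\ra+s,
$$
and let $\Theta_S$ be the set of these $\theta'$. We have
$$
 \|u\|_2\le2\ell^{-3},\qquad\|\theta'-\theta\|_2\le2/\ell,\qquad\sum_iv_i(\theta_i'-\theta_i)^2\le\|u\|_2^2,\qquad|b'|\le6n\ell .
$$
Thus, passing from $\theta$ to $\theta'$ changes each $v_i$, each $\sigma(\theta_i)$, and $\tau$ by a factor $1+o(1)$. By the triangle inequality,
$$
 \sqrt{\Delta(\theta')}\ge(1-o(1))\big(\ell^{5/2}-\ell^5\|u\|_2\big)\ge\ell^2 .
$$
The gradient of $I(m)$ with respect to $\theta$ is $(v_i\theta_i)_i$ and has norm at most $\tau$. So $I(m)$ changes by at most $\tau\le CR^{3/2}$, and (\ref{adm}) gives $\theta'\in\Theta'$. The matrices $W$ and $W(S,\theta')$ differ by a rank one perturbation and a scaling of the columns by factors $1+o(1)$. Hence (\ref{rank}) gives the claim about $D$.

Let $x\in S$. Then $\mu_\theta(x)\ge2^{-n}/w$ and $(Wu)_x=\la\theta'-\theta,x-m\ra$. Using $e^z\le1+z+z^2$ for $|z|\le1$ in each coordinate, we get
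$$
 \mu_{\theta'}(x)=\frac{\mu_\theta(x)\,e^{(Wu)_x}}{\E_\theta e^{\la\theta'-\theta,\,\cdot\,-m\ra}}\ge\frac{2^{-n}}w\,e^{(Wu)_x-\|u\|_2^2}.
$$
Let $E$ be the set from Lemma~\ref{tilt}. If $x\notin E$, then $\la\theta',x\ra-b'=(Wu)_x-s$. If $x\in E$, then the indicator in the definition of $\nu_{\theta',b'}(x)$ equals one. In both cases the last factor in that definition is at least $\varphi_\eps((Wu)_x-s)$. Since $\sum_x|(Wu)_x|\le2\eps n$ and $|s|\le1/n$, Lemma~\ref{llt} b) yields
\begin{equation}\label{prod}
 \prod_{x\in S}\nu_{\theta',b'}(x)\ge e^{-o(n)}\,|H_S^+|^{-n}\prod_{x\in S}\varphi_\eps((Wu)_x).
\end{equation}
The last product is at least $1/D(W)$ times the centered Gaussian density with covariance $\eps^2(W^*W+n\ell^{-2}\,{\rm Id})^{-1}$. By Markov's inequality this density gives mass at least $3/4$ to $\mathcal U$. It remains to integrate (\ref{prod}) in $u$ and $s$, and to note that $du\,ds\le e^{o(n)}d\sigma(\theta')\,db'$.
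\end{proof}

\subsubsection{The global estimate.}

We now prove Theorem~\ref{gen}. Fix $\theta'\in\Theta'$ and $b'$, and sum $D(S,\theta')\prod_{x\in S}\nu_{\theta',b'}(x)$ over all ordered tuples $S\in Q^n$. By (\ref{mass}), the tuples with $D(S,\theta')\le e^{2n/\ell}\sqrt{n!}$ contribute at most $e^{o(n)}\sqrt{n!}$. By (\ref{rank}), (\ref{mass}) and Lemma~\ref{det}, the others contribute at most $Cn^{3n}\exp(-cn^2/\ell^8)$. Each basis has $n!$ orderings, so Lemma~\ref{ind} gives
\begin{equation}\label{sum}
 n!\sum_S|H_S^+|^{-n}\le e^{o(n)}\sqrt{n!}\,\Sigma ,
\end{equation}
where the sum is over all bases. Moreover, the bases with $D(S,\theta_S)>e^{\xi n}\sqrt{n!}$ involve only tuples of the second kind, and contribute at most $o(1)^n\Sigma$ to the left hand side.

Let $N'=N$ for the convex hull and $N'=2N$ for the absolute convex hull, and put $\lambda=N'\mu(H_S^+)$. The set $H_S^+\cup(H_S\cap Q)$ contains no pair of opposite points. Choosing the rows that produce $S$, we get
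$$
 \pp(S\mbox{ appears})\le(N'2^{-n})^ne^{-(1-n/N)\lambda}
 =\frac{\lambda^ne^{-(1-n/N)\lambda}}{|H_S^+|^n}\le\frac{e^{o(n)}\,n!}{|H_S^+|^n}.
$$
If, in addition, $H_S$ is to contain $k=\lceil\xi n\rceil$ further points of $V$, then by Lemma~\ref{llt} b) the probability is at most
$$
 \frac{\lambda^n}{|H_S^+|^n}\,\frac{(o(1)\lambda)^k}{k!}\,e^{-\lambda/2}\le\frac{o(1)^n\,n!}{|H_S^+|^n},
$$
because $\lambda^{n+k}e^{-\lambda/2}\le2^{n+k}(n+k)!\le4^{n+k}n!\,k!$. Together with (\ref{sum}) and the sentence following it, this proves the theorem. \qed

\subsection{Proof of Theorem \ref{main}}

If $N<n^{3/2}$, the upper bound theorem gives $f(K_N)\le(Cn)^{n/4}$, in agreement with $\Psi(0)=0$. So we keep the assumption $N\ge n^{3/2}$. Put $\psi=\Psi(\alpha)$ in case a) and $\psi=\sqrt{4\pi ep/n}$ in case b). By Stirling's formula, in both cases we have to compare $f(K_N)$ with $\psi^n\sqrt{n!}$.

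\subsubsection{The upper bound.}

We always have $f(K_N)\le Cn!$ by \cite{FKR}. On the event of Theorem~\ref{struct}, every generic facet contains a basis that appears. Hence
\begin{equation}\label{upper}
 \E f(K_N)\le Cn!\,n^{-2n}+2n+(\ell^{18}R)^n+e^{o(n)}\sqrt{n!}\,\Sigma .
\end{equation}
For every $t\in\RR$,
$$
 \Sigma^{1/n}\le e^{|t|R^2/n}\int_{-6\ell}^{6\ell}e^{t(p/n-I(\tanh s))}\sigma(s)\,ds .
$$
In case a) we fix $t$, let $n\to\infty$ and substitute $x=\tanh s$. This gives $\limsup\Sigma^{1/n}\le\Psi(\alpha)$. In case b) we take $t=n/(2p)\to\infty$. We have $I(\tanh s)\sim s^2/2$ at zero, $I(\tanh s)\ge c\min(1,s^2)$, and $\int_{-6\ell}^{6\ell}\sigma\le4$. So Laplace's method gives $\Sigma^{1/n}\le(1+o(1))\sqrt{2\pi e/t}=(1+o(1))\psi$. Furthermore,
\begin{equation}\label{small}
 \ell^{19}R=o(\sqrt n)\ \mbox{ in case a)},\qquad\ell^{19}R=o(\sqrt p)\ \mbox{ in case b)}.
\end{equation}
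Thus (\ref{upper}) gives the upper bounds for the expectation, and Markov's inequality gives them in probability.

\subsubsection{The lower bound.}

It is enough to prove the lower bound in probability, and in case a) we may assume that $0<\alpha<\ln2$. Let $\omega$ be the measure on $(-1,1)^n$ with density $\prod_i(1-x_i^2)^{-1/2}$. We cover a set of large $\omega$-measure by cones over facets and estimate the contribution of each cone. Fix $\xi\in(0,1)$.

\smallskip\noindent{\bf Step 1.} There are $\delta>0$ and sets $\Omega\subset[-1+2\delta,1-2\delta]^n$ such that
\begin{equation}\label{Omega}
 I(x)=(1+o(1))p\ \mbox{ on }\Omega,\qquad\omega(\Omega)\ge(e^{-\xi}\psi)^n .
\end{equation}

In case a), restrict the integral defining $\Psi(\alpha)$ to $|x|\le1-2\delta$. For small $\delta$ the restricted integral tends to infinity as $|t|\to\infty$, and it increases as $\delta$ decreases. So its minimum over $t$ is attained and tends to $\Psi(\alpha)$ as $\delta\to0$. Choose $\delta$ such that the minimum exceeds $e^{-\xi/2}\Psi(\alpha)$. At the minimizing $t$, the normalized integrand is a probability density under which $I$ has mean $\alpha$. By Chebyshev's inequality, the product of $n$ such densities gives mass $1-o(1)$ to
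$$
 \Omega=\big\{x\in[-1+2\delta,1-2\delta]^n:|I(x)-\alpha n|\le n^{2/3}\big\},
$$
and (\ref{Omega}) follows.

In case b), fix a truncated and rescaled centered Gaussian density with variance one and entropy larger than $\frac12\ln(2\pi e)-\xi/2$. By the law of large numbers, there is a set of volume at least $(e^{-\xi}\sqrt{2\pi e})^n$ on which $\|z\|_\infty$ is bounded independently of $n$ and $\|z\|_2^2=(1+o(1))n$. Its dilation by $\sqrt{2p/n}$ satisfies (\ref{Omega}) with $\delta=1/4$.

\smallskip\noindent{\bf Step 2.} If $y=(\tanh\theta_i)_i$ belongs to $K_N$, then some $x\in V$ satisfies $\la\theta,x\ra\ge\la\theta,y\ra$. As in \cite{DFM}, Chernoff's inequality therefore gives $\pp(y\in K_N)\le2Ne^{-I(y)}$. By convexity, $I((1+\gamma)x)\ge(1+\gamma)I(x)$ for $\gamma\ge0$. Let $\gamma\to0$ so slowly that this is at least $p+\sqrt p$ on $\Omega$. By Markov's inequality, with probability $1-o(1)$ the set
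$$
 \Omega'=\{x\in\Omega:(1+\gamma)x\notin K_N\}
$$
satisfies $\omega(\Omega')\ge\omega(\Omega)/2$. With probability $1-o(1)$, the conclusions of Theorem~\ref{struct} also hold and, by Theorem~\ref{gen} and the bound on $\Sigma$, at most $(o(\psi))^n\sqrt{n!}$ bases appear and satisfy (\ref{bad}). We assume all of this.

Let $x\in\Omega'$ and let $y=\lambda x$, $0<\lambda<1+\gamma$, be the corresponding boundary point of $K_N$. It is interior to the cube, so it lies in a non-trivial facet $F$, with some parameter $\theta$. By (\ref{bdry}), $I(y)\ge(1-o(1))I(x)$, and so $\lambda\ge1-o(1)$ by convexity. Since $sI'(s)\le C_\delta I(s)$ for $|s|\le1-\delta$, we also have $I(y)\le(1+o(1))p$. Now (\ref{bdry}) shows that $\|x-m\|_2^2=o(n)$. By the concavity of $\sqrt{1-s^2}$,
$$
 \frac{\sigma(\theta_i)}{\sqrt{1-x_i^2}}\le1+C_\delta\big(|x_i-m_i|+\ell^{-2}\big).
$$
Hence the density of $\omega$ at $x$ is at most $e^{o(n)}\prod_i\sigma(\theta_i)^{-1}$, and it is also at most $C_\delta^n$. Writing $\widehat F=\conv(\{0\}\cup F)$, we have $x\in(1+o(1))\widehat F$. We conclude that
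\begin{equation}\label{cones}
 (e^{-\xi}\psi)^n\le e^{o(n)}\sum_F|\widehat F|\,\min\Big(C_\delta^n,\ \prod_i\sigma(\theta_i)^{-1}\Big),
\end{equation}
where the sum is over the non-trivial facets and $\theta$ depends on $F$.

\smallskip\noindent{\bf Step 3.} By \cite{BF,CP,Gl}, the absolute convex hull of $k$ unit vectors in $\RR^n$, $2n\le k\le e^n$, has volume at most $(C\sqrt{\ln(k/n)}/n)^n$. Non-trivial facets have at most $n^7$ vertices, so $|\widehat F|\le(C\sqrt{\ell/n})^n$. By Theorem~\ref{struct} and (\ref{small}), the cones over structured facets have total volume at most $(\ell^{19}R/\sqrt n)^n=(o(\psi))^n$.

The cone over a generic facet is the union of the simplices $\widehat S=\conv(\{0\}\cup S)$, taken over the bases $S$ formed by vertices of that facet. By Hadamard's inequality $|\widehat S|\le n^{n/2}/n!$. So the simplices satisfying (\ref{bad}) also have total volume $(o(\psi))^n$. Both contributions can therefore be discarded from (\ref{cones}).

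The matrix with rows $(x_i/\sigma(\theta_i))_i$, $x\in S$, is a rank one perturbation of $W(S,\theta)$. By (\ref{rank}), every remaining basis satisfies
$$
 |\widehat S|\prod_i\sigma(\theta_i)^{-1}\le\frac{nD(S,\theta)}{n!}\le\frac{ne^{\xi n}}{\sqrt{n!}} .
$$
A facet containing a remaining basis has fewer than $(1+\xi)n$ vertices, and hence at most $(2e/\xi)^{\xi n}$ bases. Thus (\ref{cones}) yields
$$
 f(K_N)\ge e^{-o(n)}\Big(e^{-2\xi}\big(\xi/(2e)\big)^{\xi}\,\psi\Big)^n\sqrt{n!}.
$$
Since $\xi$ can be arbitrarily small, this completes the proof. \qed

\section{Typical $0/1$ polytopes}

In this section we deduce Theorem~\ref{typical} from Theorem~\ref{cover}. We identify $\{0,1\}^n$ with $Q$ and let $V$ contain each point of $Q$ independently with probability $1/2$. By Lemma~\ref{net} with $N=2^n$, with probability at least $1-e^{-cn\ell^2}$ every halfspace containing at most $n$ points of $V$ has fewer than $n\ell^2$ points. Assume that this event occurs.

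As in the proof of Theorem~\ref{struct}, the origin is interior to $\conv V$, and each non-trivial facet spans a proper hyperplane $H$ with $|H^+|<n\ell^2$. Moreover, $n$ affinely independent vertices of the facet lie in a halfspace $A^*$ as in Theorem~\ref{cover} b), with $|A^*|<n\ell^2$. Since $b\le\|\theta\|_1$, Lemma~\ref{tilt} c) gives
$$
 \prod_i\big(1+e^{-2|\theta_i|}\big)\le2^nw\le n^4|H^+|\le n^6 .
$$
Therefore $\sum_iv_i\le C\ell$. In particular, $H$ is structured and $r(\theta)<\ell^2$.

By Theorem~\ref{cover} b) with $R=\ell^2$, these $n$ vertices lie in a set $B$ with $|B|\le Cn\ell^2$, taken from a fixed family of at most $\ell^{18n}$ sets. Applying the upper bound theorem to each $\conv(V\cap B)$, we obtain
$$
 f(\conv V)\le2n+\ell^{18n}(C\ell)^n\le\ell^{20n},
$$
which is the desired estimate. \qed

\end{document}
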